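\documentclass{amsart}
\usepackage{amssymb,mathrsfs}
\def\sF{\mathscr F}\def\OO{\mathcal O}\def\N{{\mathrm N}}
\def\Z{{\mathbb Z}}\def\Q{{\mathbb Q}}\def\C{{\mathbb C}}\def\E{{\mathbb E}}
\def\cB{\mathcal B}\def\cC{\mathcal C}\def\cE{\mathcal E}\def\cL{\mathcal L}
\def\cM{\mathcal M}\def\cP{\mathcal P}\def\cQ{\mathcal Q}\def\cR{\mathcal R}
\def\eps{\varepsilon}\def\ee{\mathbf e}\def\bg{\mathbf g}
\def\tg{\tilde g}\def\bchi{\overline\chi}
\def\le{\leqslant}\def\ge{\geqslant}
\DeclareMathOperator*{\Res}{Res}
\numberwithin{equation}{section}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{theorem}[lem]{Theorem}
\theoremstyle{definition}
\newtheorem{rem}[lem]{Remark}

\begin{document}
\title[The Second Moment of Cubic Dirichlet L-Functions]{The Second Moment of Cubic Dirichlet L-Functions over the Eisenstein Field}
\author{Claude}
\date{Autonomous unpublished manuscript}

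\begin{abstract}
We evaluate the second moment of the central values in the complete family of primitive cubic Dirichlet characters over the Eisenstein field, ordered by conductor. The formula is unconditional, has a sharp cutoff, and contains all three terms of the expected polynomial in $\log X$. The best earlier result was the upper bound $X^{1+\eps}$.
\end{abstract}
\maketitle

\section{Introduction}
Much of the unconditional progress on Chowla's non-vanishing conjecture rests on moments. For quadratic characters, Jutila \cite{Jut} evaluated the first two moments of $L(1/2,\chi)$, and Soundararajan \cite{Sound} evaluated their mollified versions.

For cubic characters over $\Q(\omega)$, $\omega=e^{2\pi i/3}$, most results concern the thin family of residue symbols $\chi_a$ with $a$ square-free. Luo \cite{Luo} found its first moment. David, de Faveri, Dunn and Stucky \cite{DDDS} found its second moment and a positive proportion of non-vanishing. Diaconu, Ion, Pa\c sol and Popa \cite{DIPP} extended this to higher orders. They also evaluated a weighted second moment of the characters $\chi_{ab^2}$, ordered by the norm of $ab^2$.

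We consider the complete family $\sF(X)$, defined in \eqref{family}, in which these characters are ordered by the norm of their conductor $ab$. G\"ulo\u glu \cite{Gul} evaluated its first moment and bounded its second moment by $X^{7/6+\eps}$. De Faveri \cite[Theorem 1.2]{dF} recently lowered this to $X^{1+\eps}$. No asymptotic formula seems to be available; see the discussion in \cite[\S1.2]{DDDS}. We prove the following.

\begin{theorem}\label{main}
There is an absolute constant $\delta>0$ such that, for $X\ge3$,
$$\sum_{\chi\in\sF(X)}|L(1/2,\chi)|^2=X\bigl(D_2\log^2X+D_1\log X+D_0\bigr)+O\bigl(X(\log X)^{-\delta}\bigr).$$
The constants $D_i$ are given by \eqref{poly}. In particular
$$D_2=\frac{(2\pi/(9\sqrt3))^3}{9(1-1/\sqrt3)^2}\prod_{p\nmid3}\Bigl(1-\frac1{\N p}\Bigr)^2\Bigl(\frac{\N p^{3/2}+1}{\N p^{3/2}-1}+\frac2{\N p}-\frac2{\N p^2}\Bigr),$$
where $p$ runs over the prime ideals of $\Z[\omega]$.
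\end{theorem}

The moment is a sum of $\chi_a\bchi_b(m)\,\bchi_a\chi_b(n)$ over four variables. We start from an observation of de Faveri \cite{dF}: after Poisson summation in $m$, the dual variable $h$ and the variable $n$ enter the characters only through $k=hn$. The sum becomes a mean square of sums $\psi(k)$ of cubic Gauss sums, weighted by the number of divisors of $k$ in a dyadic range.

Two difficulties remain. The first is the factor $X^\eps$ in the cubic large sieve. We replace it by $(\log X)^\eps$, using a sieve bound for the sequence $|\psi(k)|^2$. The second is the range in which all four variables have norm near $X^{1/2}$, where even a sharp mean square bound gives only $O(X)$. Here we show that moving the range of the divisor $n$ hardly changes the sum, so we can move it into a range already understood. This is in the spirit of Hooley's treatment of middle divisors \cite{Hoo1,Hoo2}. If $k$ has many prime factors, we use an oscillating version of his $\Delta$-function. If $k$ has few, then $h$ or $n$ lies in a sparse set, and we use a mean square bound for each fixed value of that variable.

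\section{Preliminary}
\subsection{Notation}
Put $\OO=\Z[\omega]$, $\lambda=\sqrt{-3}$, $\N k=|k|^2$ and $\ee(z)=\exp(2\pi i(z+\bar z))$. An element is \emph{primary} if it is $\equiv1\bmod3$. Unless stated otherwise, $a,b,d,e,f,j,\ell,m,n$ are primary, $p$ is a primary prime, and $h,k,r\in\OO$ with $r\ne0$. The functions $\mu$, $\tau$ and $\nu$ (the number of distinct prime factors) refer to ideals. We write $k^\circ$ for the cube-free part of $k$. An element is \emph{$y$-smooth} if all its prime factors have norm at most $y$, and \emph{$y$-rough} if none has.

The letters $c,C$ denote positive absolute constants, independent of $\eps$, which may change from line to line. A \emph{weight} is a smooth complex function supported in $[1/4,4]$. Each estimate involving such test functions is uniform when their first $J$ derivatives are bounded, where $J$ depends at most on $\eps$. By homogeneity, replacing $W(x)$ by $W(x)x^{iy}$ costs a fixed power of $1+|y|$. This allows us to separate variables by Mellin inversion.

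\subsection{Cubic characters and the family $\sF$}
Let $\chi_a(k)=(k/a)_3$ and $\chi_{a,b}(k)=\chi_a(k)\bchi_b(k)$. Cubic reciprocity says that $\chi_a(b)=\chi_b(a)$. For $k\ne0$, the map $a\mapsto\chi_a(k)$ is a ray class character modulo $9\prod_{p\mid k}p$, principal exactly when $k$ is a cube. The letter $\upsilon$ denotes one of the nine elements $\omega^i\lambda^{i'}$ with $0\le i,i'\le2$. The maps $a\mapsto\chi_a(\upsilon)$ are all the ray class characters modulo $9$, so
\begin{equation}\label{mod9}
1_{a\equiv b\,(9)}=\frac19\sum_\upsilon\chi_{a,b}(\upsilon).
\end{equation}
The family of \cite{Gul} consists of the characters $\chi_{a,b}$ with $(a,b)$ in
\begin{equation}\label{family}
\sF=\{(a,b)\ne(1,1):\mu^2(ab)=1,\ a\equiv b\bmod9\}.
\end{equation}
The congruence is equivalent to $ab^2\equiv1\bmod9$. These characters are primitive of conductor $ab$, and trivial on units and on $\lambda$. We write $\sF(X)$ for the part with $\N(ab)\le X$.

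We use the cubic large sieve in the following form.

\begin{lem}\label{sieve}
Let $A,K\ge1$, and let $|x_a|\le1$ be supported on square-free $a$ with $\N a\le4A$. Then
$$\sum_{0<\N k\le K}\Bigl|\sum_ax_a\bchi_a(k)\Bigr|^2\ll(AK)^\eps A\bigl(K+(AK)^{2/3}+AK^{1/3}\bigr).$$
\end{lem}
\begin{proof}
For square-free primary $k$, Heath-Brown \cite[Theorem 2]{HB} gives the bound $(AK)^\eps A(K+A+(AK)^{2/3})$. In general write $k=\upsilon k_1k_2^2k_3^3$ with $k_1,k_2$ primary and square-free, and restrict $\N k_1,\N k_2$ to dyadic ranges. Let $M\ge M'$ be the two sizes, and apply his theorem to the longer variable. The other variables take $O(M'(K/(MM'^2))^{1/3})$ values, and $MM'^2\ll K$. The claim follows.
\end{proof}

\subsection{Cubic Gauss sums}
Put $\tg(h,a)=\N a^{-1/2}\sum_{x\bmod a}\chi_a(x)\ee(hx/a)$ and $\tg(a)=\tg(1,a)$. Then $|\tg(a)|=\mu^2(a)$, and $\tg(h,a)=\tg(a)\bchi_a(h)$ for square-free $a$. Also
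\begin{equation}\label{mult}
\tg(h,ab)=\tg(h,a)\tg(h,b)\bchi_a(b)\qquad\text{if $(a,b)=1$ or $h=1$}.
\end{equation}
For $i\ge2$ the sum $\tg(h,p^i)$ vanishes unless $p^{i-1}\mid h$. Thus, for square-full $a$,
\begin{equation}\label{full}
|\tg(h,a)|^2\le\N((h,a)),\qquad \tg(h,a)=0\ \text{ unless }\ \N((h,a))^2\ge\N a.
\end{equation}

Normalize $dz$ so that $\C/\OO$ has volume one. If $W(|z|^2)$ is a Schwartz function, define $\check W$ by $\check W(|w|^2)=\int_\C W(|z|^2)\ee(-zw/\lambda)\,dz$. Let $\theta$ be a function on $\OO/t\OO$ such that $|\theta(j)|=1$ and $\theta(xj)=\theta(x)\theta(j)$ for primary $j$ coprime to $t$. Put $\hat\theta(h)=\sum_{x\bmod t}\theta(x)\ee(hx/(\lambda t))$, so that $\hat\theta(hj)=\overline{\theta(j)}\hat\theta(h)$. If $ab$ is square-free and coprime to $t$, Poisson summation and reciprocity give
\begin{equation}\label{poisson}
\sum_{x\in\OO}\theta\chi_{a,b}(x)W\Bigl(\frac{\N x}U\Bigr)=\frac{U\theta(ab)\chi_{a,b}(\lambda t)\tg(a)\overline{\tg(b)}}{\N t\,\sqrt{\N(ab)}}\sum_h\hat\theta(h)\bchi_{a,b}(h)\check W\Bigl(\frac{U\,\N h}{\N(tab)}\Bigr).
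\end{equation}

\subsection{Hooley's function}
For smooth $\phi$ supported in $[-3,3]$, put
$$\Delta_\phi(k;u)=\sum_{n\mid k}\phi(\log\N n-u),\qquad\Delta_\phi(k)=\sup_u|\Delta_\phi(k;u)|.$$
Let $\Delta(k)=\max_u\#\{n\mid k:u<\log\N n\le u+1\}$. Then $\Delta_\phi\ll\Delta$ and $\Delta(kk')\le\tau(k')\Delta(k)$. The last inequality also holds for $\Delta_\phi$ when $(k,k')=1$. We write $\E_y$ for the mean over primary square-free $y$-smooth $k$, with probabilities proportional to $1/\N k$.

The next lemma and its proof are variants of results in Hall and Tenenbaum \cite{HT} and, for twists by characters, in de la Bret\`eche and Tenenbaum \cite{BT} and Sofos \cite{Sof}.

\begin{lem}\label{delta}
For $y\ge2$ we have $\E_y\Delta\ll(\log y)^\eps$. If $\int\phi=0$, then $\E_y\Delta_\phi^2\ll(\log y)^\eps$.
\end{lem}
\begin{proof}
We bound $\E_y\Delta_\phi^\kappa$ for real $\phi$, where either $\kappa=1$, or $\kappa=2$ and $\int\phi=0$. Fix a large even $q$. Write $F(u)=\Delta_\phi(k;u)$ and $M_i=M_i(k)=\int|F|^i$. Since $\|F\|_\infty\ll\|F\|_q+\|F'\|_q$, and $F'$ has the same form as $F$, it suffices to prove $\E_yM_q^{\kappa/q}\ll_q(\log y)^{C/q}$.

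Clearly $\E_yM_1\ll\E_y\tau\ll\log y$. Comparing Euler products, we get
$$\E_y\Bigl|\sum_{n\mid k}\N n^{it}\Bigr|^2\ll\log y\,\bigl|\zeta_{\Q(\omega)}(1+1/\log y+it)\bigr|^2\ll(t^{-2}+t^2)\log y.$$
Hence, when $\int\phi=0$, the Fourier transform of $F$ satisfies
\begin{equation}\label{Fhat}
\E_y|\hat F(t)|^2\ll(1+t^2)^{-1}\log y.
\end{equation}
So $\E_yM_\kappa\ll\log y$ in both cases.

Let $y$ be large in terms of $q$, and put $y'=y^{1+1/q}$. Choose $p$ with $y<\N p\le y'$, with probability proportional to $1/\N p$. Let $\varrho$ be the probability density proportional to $1/v$ on $[\log y,\log y']$, so $\varrho\ll_q1/\log y$. The prime ideal theorem with its classical error term gives
$$\E_pM_q(kp)=\iint\varrho(v)\bigl(F(u)+F(u-v)\bigr)^q\,du\,dv+O_q\bigl(\tau(k)^q(\log y)^{-2q}\bigr).$$
Expand the $q$-th power. The two extreme terms give $2M_q$. By the inequalities of H\"older and Young, the terms of index $\kappa\le i\le q-\kappa$ give at most
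$$O_q\Bigl(\frac{M_\kappa^{q/(q-\kappa)}M_q^{(q-2\kappa)/(q-\kappa)}}{\log y}\Bigr)\le M_q+O_q\bigl(M_\kappa^{q/\kappa}(\log y)^{1-q/\kappa}\bigr).$$
If $\kappa=2$, the terms $i=1$ and $i=q-1$ remain. Each is at most $M_q+O_q(\|\varrho^\pm*F\|_q^q)$, where $\varrho^\pm(v)=\varrho(\pm v)$. By Sobolev's inequality and \eqref{Fhat},
$$\E_y\|\varrho^\pm*F\|_q^2\ll\int(1+t^2)|\hat\varrho(t)|^2\,\E_y|\hat F(t)|^2\,dt\ll\|\varrho\|_2^2\log y\ll_q1.$$
Raising to the power $\kappa/q$ and using concavity, we obtain
$$\E_y\E_pM_q(kp)^{\kappa/q}\le5^{\kappa/q}\,\E_yM_q^{\kappa/q}+O_q((\log y)^{\kappa/q}).$$
Under $\E_{y'}$, the probability of having exactly $i$ prime factors with norm in $(y,y']$ is at most $(2/q)^i/i!$. These factors multiply $M_q^{\kappa/q}$ by at most $4^i$, and we use this for $i\ge2$. Therefore
$$\E_{y'}M_q^{\kappa/q}\le(1+Cq^{-2})\,\E_yM_q^{\kappa/q}+O_q((\log y)^{\kappa/q}).$$
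Iterating this $O(q\log\log y)$ times finishes the proof.
\end{proof}

\section{Mean Squares of Sums of Gauss Sums}
For a weight $W$, put
$$\psi_A(k)=\sum_a\tg(a)\bchi_a(k)W\Bigl(\frac{\N a}A\Bigr),\qquad\Psi_A(h,r)=\sum_a\tg(h,a)\bchi_a(r)W\Bigl(\frac{\N a}A\Bigr).$$
Both vanish unless $A\ge1/4$.

\subsection{A fixed twist}
We apply Hecke's classical mean square argument to an incomplete version of Kubota's Eisenstein series.

\begin{lem}\label{fixed}
For $H\ge1$,
$$\sum_{0<\N h\le H}|\Psi_A(h,r)|^2\ll A(H+\N r)\Bigl(1+\Bigl(\frac{A^2}{H\,\N r^\circ}\Bigr)^{1/3}\Bigr).$$
In particular $|\psi_A(r)|^2=|\Psi_A(1,r)|^2\ll A^{5/3}\,\N r$.
\end{lem}
\begin{proof}
By Kubota's theorem \cite{Kub} (see also \cite{Pat}), the map $\gamma\mapsto\chi_{\gamma_{11}}(\gamma_{21})$ is a character of $\Gamma(3)=\{\gamma\in SL_2(\OO):\gamma\equiv I\bmod3\}$. Its conjugate is $\chi_{\gamma_{22}}(\gamma_{21})$, because $\gamma_{11}\gamma_{22}\equiv1\bmod3\gamma_{21}$. Put $r'=3r$ and $\Gamma=\{\gamma\in\Gamma(3):3r'\mid\gamma_{12}\}$. On $\Gamma$ the class $\gamma_{22}\bmod9r'$ is multiplicative, so $\chi_{\gamma_{22}}(\gamma_{21})\bchi_{\gamma_{22}}(r')$ is a character. If $\Gamma_\infty$ is the upper unipotent subgroup, then $\Gamma_\infty\backslash\Gamma$ corresponds to the bottom rows $(z,a)$ with $3\mid z$ and $(a,zr')=1$.

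Fix a smooth $\varphi_0\ge0$ on $\C$ with integral one and sufficiently small support around $0$. Put $R=A/\sqrt H$ and $\varphi(v_1,v_2)=\varphi_0(v_1/v_2)W(|v_2|^2/R)\sqrt R/|v_2|$. On $G=SL_2(\C)$ define
$$\cE(\bg)=\sum_{z\in3\OO}\sum_a\chi_a(z)\bchi_a(r')\,\varphi((z,a)\bg).$$
Then $|\cE|$ is left $\Gamma$-invariant. Unfolding gives
$$\int_{\Gamma\backslash G}|\cE|^2\ll\int_{\C^2}|\varphi(v)|\,\Bigl|\int_{\C/3r'\OO}\cE\bigl(\bigl(\begin{smallmatrix}1&x\\0&1\end{smallmatrix}\bigr)\bg(v)\bigr)dx\Bigr|\,dv,$$
where $\bg(v)\in G$ has bottom row $v$. In the inner integral, $z=0$ contributes $O(\N r)$. Each $z\ne0$ contributes
$$\sum_{a\bmod3r'z}\chi_a(zr'^2)\int_\C\varphi((z,zx)\bg(v))\,dx.$$
The character sum vanishes unless $zr'^2$ is a cube. Since $\varphi$ is supported where $\|v\|^2\asymp R$, the integral is $O(1/\N z)$. Taking a determinant shows that it vanishes unless $\N z\ll R^2$. Thus
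\begin{equation}\label{norm}
\int_{\Gamma\backslash G}|\cE|^2\ll R^2\,\N r\,\bigl(1+(R^2/\N r^\circ)^{1/3}\bigr).
\end{equation}
The same bound holds for the right derivatives of $\cE$, since they replace $\varphi$ by bounded functions with the same support.

Let $\bg_x=\bigl(\begin{smallmatrix}1&0\\x&1\end{smallmatrix}\bigr)\operatorname{diag}(H^{1/4},H^{-1/4})$. A direct computation gives
$$\int_{\C/3\OO}\cE(\bg_x)\ee(-hx/3)\,dx=\frac{\sqrt A}H\Psi_A(h,r)\int_\C\varphi_0(x)\ee\Bigl(\frac{-hx}{3\sqrt H}\Bigr)dx.$$
By Bessel's inequality, the sum in the lemma is $\ll H^2A^{-1}\int_{\C/3\OO}|\cE(\bg_x)|^2dx$. By Sobolev's inequality, $|\cE(\bg_x)|^2$ is bounded in terms of the integrals over $\bg_x\Omega$ of the squares of its derivatives of order at most $4$. Here $\Omega$ is a fixed compact neighbourhood of $I$. Hence $\int|\cE(\bg_x)|^2dx$ is bounded by the right side of \eqref{norm} times
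\begin{equation}\label{overlap}
\sup_{\bg}\sum_\gamma\operatorname{meas}\{x\in\C:\gamma\bg\in\bg_x\Omega\},
\end{equation}
where we take one $\gamma\in\Gamma$ for each top row. Each measure is $O(1/H)$, as the lower left entry of $\bg_x^{-1}\bg_{x'}$ is $\sqrt H(x'-x)$. We may assume that $\bg\in\bg_{x_0}\Omega$ for some $x_0$. Comparing top rows then gives $\N\gamma_{12}\ll H$ and $\gamma_{11}+\gamma_{12}x_0\ll1$, which leaves $O(1+H/\N r)$ choices. So \eqref{overlap} is $O(1/H+1/\N r)$, and the lemma follows.
\end{proof}

\subsection{Sieving the mean square}
Let $\eta>0$ be a small absolute constant. In this subsection $K$ is large and
\begin{equation}\label{range}
A^2\le K^{1+\eta},\qquad\N r\le K^\eta.
\end{equation}
Put $\cM=AK(1+A^2/K)^{1/3}$. Here $d$ is a generator of an arbitrary non-zero ideal, and $d^\flat$ is the product of the primes $p\,\|\,d$ with $p\nmid3r$.

\begin{lem}\label{level}
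If $\N d\le K^\eta$ and $2\le y\le K^\eta$, then
$$\sum_{\substack{0<\N(dk)\le K\\k\ y\text{-rough}}}|\psi_A(rdk)|^2\ll\frac{\log\log K}{\log y}\cdot\frac{\N(d/d^\flat)^{1/3}}{\N d}\,\cM.$$
\end{lem}
\begin{proof}
Selberg's sieve provides numbers $\sigma_\ell\ll\tau(\ell)^2$, supported on square-free $y$-smooth $\ell$ with $\N\ell\le y^2$. They satisfy $\sigma_1=1$, $\sum_{\ell\mid k}\sigma_\ell\ge0$ and $\sum\sigma_\ell/\N\ell\ll1/\log y$. Averaging $\sum_{\ell\mid k}\sigma_\ell$ over $k$ coprime to $v$ shows that
\begin{equation}\label{selberg}
0\le\sum_{(\ell,v)=1}\frac{\sigma_\ell}{\N\ell}\ll\frac{\log\log K}{\log y}\qquad(0<\N v\le K^C).
\end{equation}
Put $K_1=K/\N d$. Choose $\Phi\ge1_{[0,1]}$ with $\check\Phi$ compactly supported. Our sum is at most
$$\sum_{k\in\OO}\Phi(\N k/K_1)|\psi_A(rdk)|^2\sum_{\ell\mid k,\ (\ell,rd)=1}\sigma_\ell.$$
Open the square, writing the variables as $fa,fb$ with $(a,b)=1$. Detect $(k,f)=1$ by a sum over $j\mid f$, and apply \eqref{poisson} with $t=1$. By \eqref{mult} the Gauss sums cancel, leaving
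\begin{multline*}
K_1\sum_{(f,rd)=1}\sum_{j\mid f}\frac{\mu(j)}{\N j}\sum_{(\ell,rdf)=1}\frac{\sigma_\ell}{\N\ell}\sum_h\sum_{a,b}\frac{\mu^2(fab)\chi_{a,b}(v)}{\sqrt{\N(ab)}}\\
\times W\Bigl(\frac{\N(fa)}A\Bigr)\overline W\Bigl(\frac{\N(fb)}A\Bigr)\check\Phi\Bigl(\frac{K_1\N h}{\N(j\ell ab)}\Bigr),\qquad v=h(\lambda rdfj\ell)^2.
\end{multline*}
If $h=0$, then $a=b=1$, and \eqref{selberg} bounds the contribution by $AK_1\log\log K/\log y$.

Terms with $h\ne0$ occur only if $\N(fh)\ll K^{4\eta}$ and $A^2\gg K^{1-3\eta}$. If $v$ is not a cube, then $a\mapsto\chi_a(v)$ is non-principal, with modulus of norm $K^{O(\eta)}$. Estimate the sum over $a$ by Mellin inversion and the convexity bound on the line $3/4$. These terms then contribute $\ll K^{1+O(\eta)}A^{3/4}\ll AK^{9/10}$.

If $v\ne0$ is a cube, then $h=\ell h'$, where $h'(\lambda rdfj)^2$ is a cube. This forces $d^\flat\mid h'^\circ$, so there are $O((H/\N d^\flat)^{1/3})$ such $h'$ of norm at most $H$. The summand now depends on $\ell$ only through $\sigma_\ell/\N\ell$ and the condition $(\ell,rdfab)=1$. Summing over $\ell$ first by \eqref{selberg}, we obtain
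$$\ll K_1\frac{\log\log K}{\log y}\sum_f\sum_{j\mid f}\frac A{\N(jf)}\Bigl(\frac{A^2\,\N j}{K_1\N(f^2d^\flat)}\Bigr)^{1/3},$$
which is acceptable.
\end{proof}

We now follow the method of Shiu \cite{Shiu} and of Nair and Tenenbaum \cite{NT}.

\begin{lem}\label{shiu}
Let $F\ge0$ be a function of ideals with $F(kk')\le F(k)\tau(k')^2$ for $(k,k')=1$. Under \eqref{range},
$$\sum_{0<\N k\le K}F(k)|\psi_A(rk)|^2\ll(\N r\log K)^\eps\,\cM\max_{2\le y\le K}\E_yF.$$
\end{lem}
\begin{proof}
Put $u=\eps\log\log K$ and $y=K^{1/u}$. Let $d$ be the $y$-smooth part of $k$, so that $F(k)\le4^uF(d^\flat)\tau(d/d^\flat)^2$. The quotient $d'=d/d^\flat$ is square-full away from $3r$, and the sum of $\tau(d')^2\N d'^{-2/3}$ over such ideals is $O(\N r^\eps)$. By Lemma \ref{level}, the terms with $\N d\le K^{\eta/2}$ are therefore acceptable, after redefining $\eps$.

Every other $k$ has a $y$-smooth divisor $d$ with $K^{\eta/2}<\N d\le K^\eta$. Use Lemma \ref{level} with $2$ in place of $y$, and Rankin's trick with exponent $\sigma=R/\log y$, where $R$ is a large constant. The sum of $|\psi_A(rk)|^2$ over these $k$ is
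$$\ll\cM K^{-\eta\sigma/2}\log K\sum_{d\ y\text{-smooth}}\frac{\N(d/d^\flat)^{1/3}}{\N d^{1-\sigma}}\ll_R\cM\,\N r^\eps(\log K)^{2-R\eta\eps/2}.$$
Any $k$ with $\N k\le K$ is a product of $O(1/\eta)$ factors, each of which is prime or has norm at most $K^\eta$. Hence $\tau(k)^4\ll\sum_{d\mid k,\,\N d\le K^\eta}\tau(d)^C$, and Lemma \ref{level} gives $\sum\tau(k)^4|\psi_A(rk)|^2\ll\cM\,\N r^\eps(\log K)^C$. As $F(k)\le F(1)\tau(k)^2$ and $F(1)=\E_2F$, the Cauchy--Schwarz inequality finishes the proof once $R$ is large in terms of $\eps$.
\end{proof}

\subsection{Divisors in a window}
Put $Z(A,K,r)=\min(1+A^2/K,\ K+A/\N r^3)$.

\begin{prop}\label{mean}
For all $K\ge1$, $A$ and $r$, with $P=\N r\,(1+A^2/K)\log3K$,
$$\sum_{0<\N k\le K}\Delta(k)|\psi_A(rk)|^2\ll P^\eps A\sqrt K\,(K+A^2)^{1/2}Z(A,K,r)^{-1/40}.$$
\end{prop}
\begin{proof}
Under \eqref{range} this follows from Lemmas \ref{delta} and \ref{shiu}. Otherwise $AK\ll P^C$, so we may lose $(AK)^\eps$. Lemma \ref{sieve} then gives the stated bound with $(1+A^2/K)^{-1/6}+K^{-1/6}$ as the last factor. This suffices if $K\ge Q^{3/20}$, where $Q=A/\N r^3$. If $K<Q^{3/20}$, the last assertion of Lemma \ref{fixed} gives the factor $K^2Q^{-1/3}\le Q^{-1/30}$ instead.
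\end{proof}

\begin{prop}\label{osc}
Let $\int\phi=0$, $K\ge3$ and $P\ge\max(\N r,A^2/K,V^2/K,K/V^2)$. Then
$$\sum_{0<\N k\le K}|\Delta_\phi(k;\log V)|\,|\psi_A(rk)|^2\ll P^CAK(\log K)^{-c}.$$
\end{prop}
\begin{proof}
Put $\cL=\log K$. By Proposition \ref{mean} we may assume that $K$ is large and $P\le\cL$, so \eqref{range} holds. Let $\nu_2(k)=\sum_{\mathfrak p}\min(2,v_{\mathfrak p}(k))$. Apply Lemma \ref{shiu} to $\Delta_\phi^2$, using Lemma \ref{delta}, and to $(3/2)^{\nu_2}$, whose mean is $O(\cL^{1/2})$. Since $\frac32\log\frac32-\frac12>\frac1{10}$, the Cauchy--Schwarz inequality shows that the terms with $\nu_2(k)\ge\frac32\log\cL$ contribute $O(P^CAK\cL^{-1/20})$.

For the other $k$, consider the factorizations $k=hn$ with $\N n\asymp V$. Both factors have norm at most $H=C\sqrt{PK}$, and $\nu(h)+\nu(n)\le\nu_2(k)$. So one of them lies in
$$\mathcal X=\{x\in\OO:0<\N x\le H,\ \nu(x)\le\tfrac34\log\cL\}.$$
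From $\sum_{0<\N x\le H}(3/4)^{\nu(x)}\ll H\cL^{-1/4}$ we get $\#\mathcal X\ll H\cL^{-1/30}$. It thus suffices to bound $T=\sum|\psi_A(rxz)|^2$ over a set of pairs $(x,z)$ with $x\in\mathcal X$, $0<\N z\le H$ and $\N(xz)\le K$, in which each product $k$ occurs $O(\Delta(k))$ times.

We have $\psi_A(rxz)=\sum_a\mu^2(a)\tg(z,a)\bchi_a(rx)W(\N a/A)$. Insert $\mu^2(a)=\sum_{d^2\mid a}\mu(d)$, and let $\psi'$ and $\psi''$ be the parts with $\N d\le D$ and $\N d>D$. Then
$$T\ll\sum|\psi'|^2+\sum|\psi''\,\psi_A(rxz)|.$$
Expanding $1_{d^2\mid a}=\prod_{p\mid d}(1-1_{p\nmid a}-1_{p\|a})$ and using \eqref{mult}, we find
$$|\psi'|\le\sum_{\N d\le D}\mu^2(d)\sum_{d_1d_2\mid d}|\Psi_{A/\N d_2}(z,rxd_1^3d_2)|.$$
Now use Lemma \ref{fixed}, H\"older's inequality and $\sum_{0<\N x\le H}(H/\N x^\circ)^{1/2}\ll H$. This gives
$$\sum|\psi'|^2\ll(PD)^CAH\sum_{x\in\mathcal X}(H/\N x^\circ)^{1/3}\ll(PD)^CAK\cL^{-1/90}.$$
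In $\psi''$ we fix the square-full part $a_0$ of $a$. By \eqref{mult} and \eqref{full},
$$|\psi''|\le\sum_{\N a_0>D^2}\tau(a_0)\sum_{\substack{j\mid(a_0,z)\\\N j^2\ge\N a_0}}\N j^{1/2}\,|\psi_{A/\N a_0}(ra_0xz)|.$$
Write $xz=jk$, and apply the Cauchy--Schwarz inequality and Proposition \ref{mean} with length $K/\N j$. The pair $(a_0,j)$ contributes $\ll P^C(\cL\,\N a_0)^\eps AK\,\N a_0^{-1/2}\N j^{-1/4}$ to $\sum|\psi''\psi_A|$. Since $a_0$ is square-full and $\N j^2\ge\N a_0$, the total is $O(P^C\cL^\eps AKD^{-1/5})$. We take $D$ to be a small power of $\cL$.
\end{proof}

\section{A Character Sum in Four Variables}
Every pair $(a,b)$ is uniquely $(a_0a_1,b_0b_1)$, where $a_0b_0$ is square-full and $a_1b_1$ is square-free and coprime to $a_0b_0$. We call $(a_0,b_0)$ its \emph{type}, and put $s=\N(a_0b_0)$. There are $O(S^{1/2+\eps})$ types with $s\le S$. For $A,B,U,V\ge1/4$ let
$$\rho=\max(A,B,U,V)/\min(A,B,U,V).$$
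Fix a type, weights $W_i$, elements $r$ and $\upsilon$, and numbers $|\xi_n|\le1$ supported on $V/4\le\N n\le4V$. Define
$$\Sigma=\sum_{a,b}\bchi_{a,b}(r)W_1\Bigl(\frac{\N a}A\Bigr)W_2\Bigl(\frac{\N b}B\Bigr)\sum_{m,n}\chi_m(\upsilon)W_3\Bigl(\frac{\N m}U\Bigr)\xi_n\,\chi_{a,b}(m)\bchi_{a,b}(n),$$
where $(a,b)$ has the given type and $ab^2$ is not a cube.

\begin{prop}\label{four}
Let $X\ge3$ and $ABUV\le X^6$. Put $K=ABV/U$, $Z=Z(A,K,r)$ and $P=\rho s\,\N r\log X$. Then $\Sigma\ll P^\eps\cB$, where
$$\cB=\Bigl(\frac{ABUV}s\Bigr)^{1/2}\Bigl(\frac K{\sqrt s}+\frac{A^2}{\N a_0^2}\Bigr)^{1/4}\Bigl(\frac K{\sqrt s}+\frac{B^2}{\N b_0^2}\Bigr)^{1/4}\min\Bigl(1,\frac{s^C}Z\Bigr)^{1/80}.$$
Consequently
\begin{equation}\label{types}
\sum_{\text{types}}|\Sigma|\ll(\rho\,\N r\log X)^\eps\sqrt{ABUV}\,(K+A^2)^{1/4}(K+B^2)^{1/4}(1+Z)^{-c}.
\end{equation}
\end{prop}
\begin{proof}
The second assertion follows from the first, since $\max(\N a_0,\N b_0)^2\ge s$ and the sum of $s^{-5/8+c}$ over types converges for small $c$.

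Let $\eps$ be small. Let $\cC$ be the supremum of $|\Sigma|/(P^\eps\cB)$ over all admissible data for the given $X$, with the derivatives of the weights up to order $J$ bounded by one. Trivially $\cC\ll X^C$. We must show that $\cC\ll1$, and we may assume that $X$ is large.

Put $\theta(x)=\chi_x(\upsilon)\chi_{a_0,b_0}(x)$ for primary $x$, and $\theta(x)=0$ otherwise. This has period $t=9\prod_{p\mid a_0b_0}p$, and $\hat\theta(h)\ll\N t^{1/2}\N((h,t))^{1/2}$. Put
$$A_1=A/\N a_0,\qquad B_1=B/\N b_0,\qquad K_1=K\,\N t/s\ll K/\sqrt s,$$
and absorb $\bchi_{a_0,b_0}(rn)$ into $\xi_n$. For arbitrary primary $a,b$, let $\cP(a,b;U)$ be the right side of \eqref{poisson} for $W=W_3$, with the term $h=0$ omitted. Put
$$\cQ(a,b)=\bchi_{a,b}(r)W_1\Bigl(\frac{\N a}{A_1}\Bigr)W_2\Bigl(\frac{\N b}{B_1}\Bigr)\cP(a,b;U)\sum_n\xi_n\bchi_{a,b}(n).$$
Then $\Sigma$ is the sum of $\cQ(a,b)$ over coprime $a,b$, leaving out $(1,1)$ if $a_0b_0^2$ is a cube.

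For $E\ge2$ let $\mu_E(f)=\sum_{e\mid f,\,\N e\le E}\mu(e)$. This vanishes for $1<\N f\le E$. Hence $\Sigma=\Sigma_1-\Sigma_2-\Sigma_3$, where
\begin{gather*}
\Sigma_1=\sum_{\N e\le E}\mu(e)\sum_{a,b}\cQ(ea,eb),\qquad\Sigma_2=\sum_{\N f>E}\mu_E(f)\cQ(f,f),\\
\Sigma_3=\sum_{\N f>E}\mu_E(f)\sum_{(a,b)=1,\ ab\ne1}\cQ(fa,fb),
\end{gather*}
and $\cQ(1,1)$ is added to $\Sigma_2$ if $a_0b_0^2$ is a cube. Below, $\eps'>0$ is arbitrary.

\smallskip\noindent\emph{Estimate of $\Sigma_1$.}
For $4^{-3}\le x\le4^3$ write $\check W_3(z/x)=\int w(z,y)x^{iy}dy$, where $w(z,y)$ decays like a large power of $1+z$ and of $1+|y|$. By \eqref{mult}, the term $e$ of $\Sigma_1$ is, up to a factor of modulus at most one that does not depend on $U$ or $V$,
\begin{multline}\label{dual}
\frac U{\N t\sqrt{A_1B_1}}\int\sum_{\substack{h\ne0,\ n\\(hn,e)=1}}w\Bigl(\frac{\N(hn)}{K_1},y\Bigr)\hat\theta(h)\,\xi_n\Bigl(\frac{\N n}V\Bigr)^{iy}\\
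\times\psi_{A_1/\N e}(r_1ehn)\,\overline{\psi_{B_1/\N e}(r_2ehn)}\,dy.
\end{multline}
Here $\N r_1,\N r_2\ll s^C\N r$, and the two weights are $W_1(x)x^{iy-1/2}$ and $\overline W_2(x)x^{-iy-1/2}$.

Fix the primary part $j$ of $(h,t)$, and put $k=hn/j$. Each $k$ arises $O(\Delta(k))$ times. Apply the Cauchy--Schwarz inequality and Proposition \ref{mean} with the lengths $2^iK_1/\N j$, $i\ge0$. With $Z_1=\max(1,Z/s^C)$, this bounds \eqref{dual} by
$$\frac{(PE)^{\eps'}}{\N e}\sqrt{A_1B_1UV}\Bigl(K_1+\frac{A_1^2}{\N e^2}\Bigr)^{1/4}(K_1+B_1^2)^{1/4}\min\Bigl(1,\frac{\N e^4}{Z_1}\Bigr)^{1/80}.$$
Since $K_1+A_1^2/\N e^2\ll(K_1+A_1^2)(\N e^{-2}+Z_1^{-1})$, this is $O((PE)^{\eps'}\cB/\N e)$. Hence $\Sigma_1\ll(PE)^{2\eps'}\cB$.

\smallskip\noindent\emph{Estimate of $\Sigma_2$.}
This sum is empty unless $A_1\asymp B_1$. Using $\sum_{\N f\le4A_1}|\mu_E(f)|\ll A_1\log E$ and estimating trivially, we get
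$$\Sigma_2\ll\tau(t)\sqrt{A_1B_1UVK_1}\,\log E\ll(PE)^{\eps'}\cB.$$

\smallskip\noindent\emph{Estimate of $\Sigma_3$.}
Suppose $fab$ is square-free and coprime to $t$. Detecting $(h,f)=1$ by M\"obius inversion gives
\begin{equation}\label{back}
\cP(fa,fb;U)=\sum_{j\mid f}\mu(j)\frac{\N f}{\N j}\theta(f^2/j)\bchi_{a,b}(fj)\,\cP(a,b;U'),\qquad U'=\frac{U\,\N j}{\N f^2}.
\end{equation}
By \eqref{poisson}, $\cP(a,b;U')$ is again a sum over $m$ with $\N m\asymp U'$. Fix $f$ and $j$. Restore the term $a=b=1$, which is $O(U'V)$ and occurs only if $\N f\asymp A_1$. Remove the condition $(a,b)=1$ with a M\"obius variable $e$, and apply the Cauchy--Schwarz inequality in $m,n$. This leads to the sums
$$T=\sum_{\N m\asymp U'}\sum_{\N n\asymp V}\Bigl|\sum_a\mu^2(a)\chi_a(m)\bchi_a(r'n)W\Bigl(\frac{\N a}{A'}\Bigr)\Bigr|^2,\qquad r'=rfj(et)^3,$$
where $(W,A')$ is $(W_1,A_1/\N(ef))$ or $(\overline W_2,B_1/\N(ef))$.

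Majorize the range of $n$ by finitely many weights, and open the square. The diagonal is $O(A'U'V)$. The rest is a sum over types of sums $\Sigma$, with the roles of $m$ and $n$ exchanged. These are admissible for the same $X$ if $E$ is a large power of $P$. Let $H=(ABUV)^{1/4}$, so that each of $A_1,B_1,U,V$ is $HP^{O(1)}$. By the definition of $\cC$,
\begin{align*}
T&\ll A'U'V+\cC P^C\N(ef)^{C\eps}A'^2\sqrt{U'V}\\
&\ll P^CH^3\frac{\N j}{\N f^3}\Bigl(\frac1{\N e}+\cC\,\frac{\N(ef)^{C\eps}}{\N e^2}\Bigr).
\end{align*}
The last bound, with $e=1$, also covers the restored term. Summing over $e$, $j$ and $f$, we obtain $\Sigma_3\ll(1+\cC)P^CH^3E^{-1/2}$.

Finally $\cB\gg H^3P^{-C}$. Take $E$ to be a large absolute power of $P$, and then $\eps'$ small. We get $\cC\ll1+\cC/\log X$, whence $\cC\ll1$.
\end{proof}

\section{Second Moment}
For $\chi=\chi_{a,b}$ in $\sF$, put $\Lambda(s,\chi)=(3\N(ab))^{s/2}(2\pi)^{-s}\Gamma(s)L(s,\chi)$. The product $\Lambda(1/2+u,\chi)\Lambda(1/2+u,\bchi)$ is entire and even in $u$. As in \cite[Theorem 5.3]{IK}, it follows that
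$$|L(1/2,\chi)|^2=2\sum_{m,n}\frac{\chi(m)\bchi(n)}{\sqrt{\N(mn)}}\Upsilon\Bigl(\frac{\N(mn)}{\N(ab)}\Bigr),\qquad\Upsilon(y)=\frac1{2\pi i}\int_{(2)}G(u)y^{-u}\frac{du}u,$$
where
$$G(u)=\Bigl(\frac3{4\pi^2}\Bigr)^u\frac{\Gamma(1/2+u)^2}{\Gamma(1/2)^2}(1-3^{-1/2-u})^{-2}.$$
We have $y^i\Upsilon^{(i)}(y)\ll_{i,J}(1+y)^{-J}$. Write the second moment as $S_1+S_2$, where $S_1$ contains the terms in which $mn^2$ is a cube.

\subsection{The main term $S_1$}
The condition means that $m=em_1^3$ and $n=en_1^3$ with $(m_1,n_1)=1$. With $x=\N p^{-1/2-u}$, put $I_p(u)=(1+x^3)/((1-x^2)(1-x^3))$. Then
$$S_1=\frac1{\pi i}\int_{(2)}G(u)\sum_{(a,b)\in\sF(X)}\N(ab)^u\prod_{p\nmid ab}I_p(u)\,\frac{du}u.$$
Let $\zeta_3(w)=(1-3^{-w})\zeta_{\Q(\omega)}(w)$. The product $\prod_pI_p(u)$ is $\zeta_3(1+2u)$ times a product that converges absolutely for $\Re u>-1/6$. Move the contour to $\Re u=-1/8$. This leaves $O(X^{7/8+\eps})$ and the residue at $u=0$, which we write as an integral over a small circle. For $u$ on that circle, \eqref{mod9} gives
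$$1+\sum_{(a,b)\in\sF}\N(ab)^{-w}\prod_{p\mid ab}I_p(u)^{-1}=\frac19\sum_\upsilon\prod_p\Bigl(1+\frac{\chi_p(\upsilon)+\bchi_p(\upsilon)}{I_p(u)\,\N p^w}\Bigr).$$
Each product equals two Hecke $L$-functions modulo $9$ times a product that converges absolutely for $\Re w>1/2$. Only $\upsilon=1$ gives a pole. By Perron's formula and the convexity bound, $S_1$ differs by $O(X^{1-c})$ from
\begin{equation}\label{poly}
X\sum_{i=0}^2D_i\log^iX:=\frac29\Res_{u=0}\Res_{w=1}\frac{G(u)\zeta_3(1+2u)\zeta_3(w)^2\mathcal H(u,w)X^{u+w}}{u(u+w)}.
\end{equation}
Here $\mathcal H(u,w)=\prod_p(1-\N p^{-1-2u})(1-\N p^{-w})^2(I_p(u)+2\N p^{-w})$ is holomorphic near $(0,1)$. Since $\zeta_3$ has residue $2\pi/(9\sqrt3)$, we obtain the stated value of $D_2$.

\subsection{Estimate of $S_2$: unbalanced ranges}
For $A,B,U,V\ge1/4$ put
$$Y=AB,\qquad\cL=\log(3+Y),\qquad\alpha=A/B,\qquad\beta=U/V,\qquad\gamma=Y/(UV).$$
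Given four weights, define $\cR=\cR(U,V)$ by
\begin{multline*}
\cR=\frac1{Y\sqrt{UV}}\sum_{(a,b)\in\sF}\ \sum_{mn^2\ne\text{cube}}\chi_{a,b}(m)\bchi_{a,b}(n)\\
\times W_1\Bigl(\frac{\N a}A\Bigr)W_2\Bigl(\frac{\N b}B\Bigr)W_3\Bigl(\frac{\N m}U\Bigr)W_4\Bigl(\frac{\N n}V\Bigr).
\end{multline*}

\begin{prop}\label{box}
We have $\cR\ll(1+1/\gamma)^C(\rho\cL)^{-c}$.
\end{prop}

Write $F\lesssim F'$ for $F\ll(\rho\cL)^\eps(1+1/\gamma)^CF'$. In this subsection we prove the weaker bound
\begin{equation}\label{unbal}
\cR\lesssim\rho^{-c}.
\end{equation}
By conjugation we may assume $\alpha,\beta\ge1$, and then $\rho\le\alpha\beta\max(\gamma,1/\gamma)$. We may also assume that $Y$ is large and $U\le Y^2$, since otherwise the trivial bound proves Proposition \ref{box}. The parametrization $m=em_1^3$, $n=en_1^3$ gives
\begin{equation}\label{diag}
\#\{(m,n):\N m\asymp U,\ \N n\asymp V,\ mn^2\text{ a cube}\}\ll\sqrt{UV}\,\beta^{-1/6}.
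\end{equation}

\smallskip\noindent\emph{Summation in $m$.}
Restore the terms \eqref{diag}, use \eqref{mod9}, and apply Proposition \ref{four} with type $(1,1)$. Here $K=Y/\beta\le A^2$ and $Z\gg\min(\alpha\beta,\sqrt Y)\gg(\alpha\beta)^{1/6}$. Hence
\begin{equation}\label{R1}
\cR\lesssim(1+\alpha/\beta)^{1/4}(\alpha\beta)^{-c}.
\end{equation}

\smallskip\noindent\emph{Summation in $a$.}
Let $1\le D\le\rho^C$. Write $\mu^2(ab)=\mu^2(b)\sum_{d^2\mid ab}\mu(d)$. As in \cite{Sound}, split $\cR=\cR'+\cR''$ according as $\N d\le D$ or $\N d>D$.

In $\cR'$ fix $d$ and $e=(d,b)$, and write $a=(d^2/e)a'$, $b=eb'$. By reciprocity the character is $\chi_{m,n}(a')\bchi_{m,n}(b')\bchi_{m,n}(d^4/e)$. Apply \eqref{mod9} and then \eqref{types}, with $(m,n,a',b')$ in the role of $(a,b,m,n)$. This gives
\begin{equation}\label{head}
\cR'\lesssim\gamma^{-1/2}\max_{d,e}\,(1+K'/V^2)^{1/2}(1+Z')^{-c},
\end{equation}
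where $\N d\le D$, $e\mid d$, $\N e\le4B$, and
$$K'=\frac{V^2\beta}\alpha\N(d/e)^2=\frac{B^2}\gamma\N(d/e)^2,\qquad Z'=\min\Bigl(\frac{U^2}{K'},\ K'+\frac U{\N d^{12}}\Bigr).$$

In $\cR''$, the coefficient of $(a,b)$ produced by the sieve depends only on its type. It is $O(s^\eps)$, and vanishes unless $s>D^2$ and $b_0$ is square-free. In that case $\N a_0^2\ge s$. First consider the pairs for which $ab^2$ is a cube, that is, $a=b\ell^3$. Since $\mu^2(ab)=0$, their coefficient is bounded by $\#\{d\mid b\ell:\N d\le D\}$. They contribute $\lesssim\gamma^{-1/2}\alpha^{-1/6}$. For the other pairs, restore the terms \eqref{diag} at a cost $O(D^{-1/2})$. Proposition \ref{four}, with $K=Y/\beta$, bounds the result by
$$\lesssim Y^{-1/2}\sum_{\text{types},\ s>D^2}s^{-1/2+\eps}\Bigl(\frac K{\sqrt s}+\frac{A^2}s\Bigr)^{1/4}\Bigl(\frac K{\sqrt s}+B^2\Bigr)^{1/4}.$$
Multiplying out, we obtain
\begin{equation}\label{tail}
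\cR''\lesssim D^{-1/4}+(\alpha/\beta)^{1/4}D^{-3/4}+\gamma^{-1/2}\alpha^{-1/6}.
\end{equation}

If $\gamma\ge1$, the choice $D=\gamma^{1/4}$ in \eqref{head} and \eqref{tail} gives
\begin{equation}\label{R2}
\cR\lesssim\alpha\beta\,\gamma^{-1/16}.
\end{equation}
If $\alpha\ge\beta$, take instead $D=(\alpha/\beta)^{3/8}$. Then $U^2/K'\ge V^2/K'\ge(\alpha/\beta)^{1/4}$. Since $U^2\ge Y/\gamma$, we also have
$$(1+\gamma)(K'+U/\N d^{12})\gg\N d^2+\sqrt Y/\N d^{12}\gg Y^{1/14}.$$
Thus $(1+\gamma)Z'\gg(\alpha/\beta)^{1/14}$, and \eqref{head} and \eqref{tail} give
\begin{equation}\label{R3}
\cR\lesssim(\alpha/\beta)^{-c}.
\end{equation}
By \eqref{R1}, combined when $\alpha\ge\beta$ with \eqref{R3} in a weighted geometric mean, we have $\cR\lesssim(\alpha\beta)^{-c}$. A further geometric mean with \eqref{R2} proves \eqref{unbal}.

\subsection{Estimate of $S_2$: the balanced range}
We claim that, for large $Y$ and $\rho\le\cL^2$,
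\begin{equation}\label{shift}
\cR(U,V)-\cR(U/2,V/2)\ll\rho^C\cL^{-c}.
\end{equation}

We first restore the terms $m=em_1^3$, $n=en_1^3$. For a weight $W$ and any $x>0$, counting lattice points gives
$$\sum_{(e,ab)=1}W(\N e/x)=\kappa_{ab}\,x\int W+O(\tau(ab)x^{3/4}),$$
where $\kappa_{ab}\ll1$ is a density. Take $x=V/\N n_1^3$, and sum over $m_1,n_1$ with $\N(m_1/n_1)^3\asymp\beta$. The main term is homogeneous of degree one in $(U,V)$, so it cancels in \eqref{shift}. The error contributes $O(\rho^CY^{-1/10})$. By \eqref{mod9}, it remains to prove
\begin{equation}\label{shift2}
\Sigma(U,V)-2\Sigma(U/2,V/2)\ll\rho^CY^{3/2}\cL^{-c}
\end{equation}
for type $(1,1)$, with $\upsilon=1$, $\N r\ll1$ and $\xi_n=W_4(\N n/V)$.

Decompose both sums as $\Sigma_1-\Sigma_2-\Sigma_3$, with the same $E$. They have the same $K_1$, and now $\hat\theta(h)=\hat\theta(hn)\ll1$. In \eqref{dual} put $k=hn$, and take the difference in \eqref{shift2}. The sum over $n\mid k$ becomes exactly $\Delta_\phi(k;\log V)$, where
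$$\phi(v)=\phi_0(v)-\phi_0(v+\log2),\qquad\phi_0(v)=\exp(iyv)\,W_4(\exp v).$$
As $\int\phi=0$, we may apply the Cauchy--Schwarz inequality and Proposition \ref{osc} with the lengths $2^iK_1$. The contribution of $\Sigma_1$ to \eqref{shift2} is $O((\rho E)^CY^{3/2}\cL^{-c})$. The same argument gives the same bound for $\Sigma_2$. There we fix $f$ and use Proposition \ref{osc} with $\psi\equiv1$, which is the case $A=1$ with a weight supported near $1$.

For $\Sigma_3$ we treat the two sums separately. Use \eqref{back}, undo the Poisson summation, and detect $(n,f)=1$ by a sum over $j'\mid f$. After conjugation, each $(f,j,j')$ gives $\N(f/j)$ times a sum $\Sigma$ of type $(1,1)$, with sizes
$$A/\N f,\qquad B/\N f,\qquad V/\N j',\qquad U\,\N j/\N f^2.$$
For these sizes $\cB\ll\rho^CY^{3/2}\N j^{1/2}\N f^{-3}$. Proposition \ref{four} therefore gives $\Sigma_3\ll\rho^C\cL^\eps Y^{3/2}E^{-1/2}$. Taking $E$ to be a small power of $\cL$ proves \eqref{shift2}, and hence \eqref{shift}.

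We can now prove Proposition \ref{box}. If $\rho>\cL$, it follows from \eqref{unbal}. Otherwise let $\Theta\le\cL$ be a power of $2$. Iterate \eqref{shift}, and apply \eqref{unbal} to $\cR(U/\Theta,V/\Theta)$, whose ratio of sizes is at least $\Theta/\rho$. We get
$$\cR(U,V)\ll(\rho\Theta)^C\cL^{-c}+\rho^C\cL^\eps\Theta^{-c}\ll\rho^C\cL^{-c},$$
on taking $\Theta$ close to a small power of $\cL$ and decreasing $c$. A weighted geometric mean of this and \eqref{unbal}, with $\eps$ fixed and sufficiently small, proves the proposition. \qed

\subsection{Gluing the pieces}
For a weight $W$, put $L_U=U^{-1/2}\sum_m\chi_{a,b}(m)W(\N m/U)$. We claim that, for all $U$,
\begin{equation}\label{LU}
\sum_{\substack{(a,b)\in\sF\\\N a\asymp A,\ \N b\asymp B}}|L_U|^2\ll Y.
\end{equation}
Proposition \ref{box} and \eqref{diag} give the bound $Y(1+U^2/Y)^C$. If $U^2>Y$, apply \eqref{poisson}, with $\theta$ the indicator of the primary elements. Write $h$ as a unit times $\lambda^im$. Then $\chi_{a,b}(h)=\chi_{a,b}(m)$, and $\hat\theta(h)$ does not depend on $m$. After a dyadic partition and separation of variables, $L_U$ is bounded by a superposition of sums $|L_{U'}|$ with coefficients $O((UU'/Y)^{1/2}(1+3^iUU'/Y)^{-J})$. Since $1+U'^2/Y\le(1+UU'/Y)^2$, the bound already obtained and Minkowski's inequality give \eqref{LU}.

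Next we show that Proposition \ref{box} remains true with $\sF(X)$ in place of $\sF$. We may assume that $Y\asymp X$ is large and $V\le U\le Y^2$. Let $T$ be a sufficiently small fixed power of $\rho\cL$. Smooth the condition $\N(ab)\le X$ over the interval $[X,X+X/T]$. Separating variables costs $T^C$, so the smoothed sum obeys the required bound.

Let $\mathcal I$ be the set of pairs in our ranges with $\N(ab)$ in this interval. Counting the longer variable in an annulus gives $\#\mathcal I\ll Y/T$. By \eqref{diag}, the smoothing changes $\cR$ by
\begin{equation}\label{smooth}
\ll Y^{-1}\sum_{\mathcal I}(1+|L_UL_V|).
\end{equation}
The ratio $\rho'$ of the sizes $(A,B,V,V)$ satisfies $\rho\le(1+1/\gamma)\rho'^3$. Majorize $\mathcal I$ smoothly, and apply \eqref{diag} and Proposition \ref{box} to these sizes. This gives
$$\sum_{\mathcal I}|L_V|^2\ll\frac YT+YT^C(1+1/\gamma)^C(\rho\cL)^{-c}\ll(1+1/\gamma)^C\frac YT.$$
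By \eqref{LU} and the Cauchy--Schwarz inequality, \eqref{smooth} is $O((1+1/\gamma)^CT^{-1/2})$, as required.

Finally, insert smooth dyadic partitions in $\N a,\N b,\N m,\N n$ into $S_2$, and separate the variables in $\Upsilon$. The decay of $\Upsilon$ absorbs the factor $(1+1/\gamma)^C$, so each piece is $O(Y(\rho\cL)^{-c})$. For a given $Y$ there are $O((i+1)^3)$ pieces with $2^i\le\rho<2^{i+1}$. Therefore
$$S_2\ll\sum_{\substack{Y\le4X\\Y\text{ a power of }2}}\frac Y{(\log(3+Y))^c}\sum_{i\ge0}\frac{(i+1)^3}{2^{ci}}\ll\frac X{(\log X)^c}.$$
Together with \eqref{poly}, this proves Theorem \ref{main}. \qed

\begin{rem}
The general conjectures of \cite{CFKRS} suggest an error term $O(X^{1-\delta})$, and we have not proved this. By \eqref{unbal}, we do save a power of $X$ whenever two of the four variables differ in size by a power of $X$. The obstacle is the single range in which all four have norm $X^{1/2+o(1)}$. There our saving comes from the typical number of prime factors of $k$, so it is only logarithmic.
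\end{rem}

\begin{thebibliography}{99}
\bibitem{BT} R. de la Bret\`eche and G. Tenenbaum, \emph{Oscillations localis\'ees sur les diviseurs}, J. London Math. Soc. (2) \textbf{85} (2012).
\bibitem{CFKRS} J. B. Conrey, D. W. Farmer, J. P. Keating, M. O. Rubinstein and N. C. Snaith, \emph{Integral moments of $L$-functions}, Proc. London Math. Soc. (3) \textbf{91} (2005).
\bibitem{DDDS} C. David, A. de Faveri, A. Dunn and J. Stucky, \emph{Non-vanishing for cubic Hecke $L$-functions}, arXiv:2410.03048.
\bibitem{DIPP} A. Diaconu, B. Ion, V. Pa\c sol and A. A. Popa, \emph{On the second moment and non-vanishing of central values of Hecke $L$-functions of $r$-th order characters}, arXiv:2607.27131.
\bibitem{dF} A. de Faveri, \emph{Optimal large sieve for fixed order characters}, arXiv:2610.04045.
\bibitem{Gul} A. M. G\"ulo\u glu, \emph{Non-vanishing of cubic Dirichlet $L$-functions over the Eisenstein field}, arXiv preprint, June 2023.
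\bibitem{HT} R. R. Hall and G. Tenenbaum, \emph{Divisors}, Cambridge Tracts in Math. 90, 1988.
\bibitem{HB} D. R. Heath-Brown, \emph{Kummer's conjecture for cubic Gauss sums}, Israel J. Math. \textbf{120} (2000).
\bibitem{Hoo1} C. Hooley, \emph{On the representation of a number as the sum of two squares and a prime}, Acta Math. \textbf{97} (1957).
\bibitem{Hoo2} C. Hooley, \emph{On a new technique and its applications to the theory of numbers}, Proc. London Math. Soc. (3) \textbf{38} (1979).
\bibitem{IK} H. Iwaniec and E. Kowalski, \emph{Analytic number theory}, Amer. Math. Soc. Colloq. Publ. 53, 2004.
\bibitem{Jut} M. Jutila, \emph{On the mean value of $L(1/2,\chi)$ for real characters}, Analysis \textbf{1} (1981).
\bibitem{Kub} T. Kubota, \emph{Ein arithmetischer Satz \"uber eine Matrizengruppe}, J. Reine Angew. Math. \textbf{222} (1966).
\bibitem{Luo} W. Luo, \emph{On Hecke $L$-series associated with cubic characters}, Compos. Math. \textbf{140} (2004).
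\bibitem{NT} M. Nair and G. Tenenbaum, \emph{Short sums of certain arithmetic functions}, Acta Math. \textbf{180} (1998).
\bibitem{Pat} S. J. Patterson, \emph{A cubic analogue of the theta series}, J. Reine Angew. Math. \textbf{296} (1977).
\bibitem{Shiu} P. Shiu, \emph{A Brun--Titchmarsh theorem for multiplicative functions}, J. Reine Angew. Math. \textbf{313} (1980).
\bibitem{Sof} E. Sofos, \emph{Twists of Hooley's $\Delta$-function over number fields}, arXiv:1609.09002.
\bibitem{Sound} K. Soundararajan, \emph{Nonvanishing of quadratic Dirichlet $L$-functions at $s=1/2$}, Ann. of Math. (2) \textbf{152} (2000).
\end{thebibliography}
\end{document}
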